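# Characteristic polynomials of black box matrices in essentially quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wiedemann's algorithm finds the minimal polynomial of an $n\times n$ matrix from $O(n)$ matrix–vector products, with quadratic additional work and linear storage. Kaltofen asked whether the characteristic polynomial can be found as efficiently. Existing reductions need about $n^{1/2}$ runs of Wiedemann's algorithm in the worst case. We show that $O(\log n/\log\log n)$ runs suffice. In characteristic zero or greater than $n$, our randomized algorithm uses $O(n\log n/\log\log n)$ products, $O(n^2\log^2 n)$ further operations and $O(n)$ storage. The same bounds hold, up to logarithmic factors, over every finite field. This answers the question up to logarithmic factors, and gives essentially quadratic time for sparse matrices.

## 1. Introduction

A black box matrix is a matrix $A$ that can be accessed only through products $y\mapsto Ay$, or *calls*. The model describes sparse and structured matrices that are too large for elimination. Its basic algorithm, due to Wiedemann (1986), computes the minimal polynomial with $O(n)$ calls, $O(n^2)$ other operations and $O(n)$ storage. Linear systems, rank and determinant can be treated at essentially the same cost. See Kaltofen and Pan (1991), Kaltofen and Saunders (1991) and Chen et al. (2002).

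The characteristic polynomial has resisted this treatment, because a Krylov sequence does not reveal how often an eigenvalue is repeated. Open Problem 3 of Kaltofen (2000) asks for a Monte Carlo algorithm that computes it with $O(n)$ calls, $n^2(\log n)^{O(1)}$ other operations and $O(n)$ storage. Progress was made by Eberly (2000), Villard (2000) and Dumas, Pernet and Saunders (2009), but their worst-case costs exceed the target by a factor of at least $n^{1/2}$.

Our viewpoint resembles that taken by Delaigle and Hall (2012) in their study of partial least squares. They replace an iteratively orthogonalized basis by an explicit Krylov sequence, and so reduce the procedure to a Hankel matrix of moments of a discrete spectral measure. In exact linear algebra the corresponding step goes back to Wiedemann. From this viewpoint, the Krylov moments belong to a measure with the right atoms and the wrong masses. To correct $d$ masses one needs only $d$ moments of the right measure, namely the one that counts eigenvalues.

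In this paper we obtain such moments by adding to $A$ a feedback loop with $k$ channels and a delay of $L$ steps. The feedback separates up to $k$ copies of every eigenvalue, so that a single Krylov sequence sees all of them. The delay leaves the first $L$ moments of the counting measure exactly unchanged. The dimension grows by $kL$, but at most $n/k$ eigenvalues can have multiplicity $k$ or more, and so $kL=O(n)$ is always enough.

In characteristic zero or greater than $n$, the resulting algorithm meets Kaltofen's bounds on arithmetic and storage. It exceeds his bound on calls by a factor $O(\log n/\log\log n)$, which we have not been able to remove. We also treat all finite fields, and we compute the dimensions of all eigenspaces in any characteristic.

Several ingredients are borrowed. Villard (2000) showed that a random perturbation of rank $k$ exposes the $(k+1)$st invariant factor, and Theorem 3.2 extends this to perturbations with delay. The structured and diagonal random multipliers follow Kaltofen and Saunders (1991) and Chen et al. (2002). The determinant formula for a feedback loop is standard in control theory; see Kailath (1980). Recovering multiplicities from discrete logarithms, as in Section 4.2, was proposed by Dumas, Pernet and Saunders (2009). What is new is the use of a delay, balanced against the rank, to obtain many exact equations for the multiplicities from one Krylov sequence.

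## 2. Black box matrices

### 2.1. The model and the invariant factors

Let $A$ be an $n\times n$ matrix over a field $\mathbb F$, and put $\chi(x)=\det(xI-A)$. Let $f_1,f_2,\ldots$ be its monic invariant factors, ordered so that $f_{j+1}\mid f_j$, with $f_j=1$ for $j>n$. Then $f_1$ is the minimal polynomial. The order of $f_j$ at $\lambda$ is the size of the $j$th largest Jordan block at $\lambda$. Write
$$
\chi_k=f_1\cdots f_k ,
$$
so that $\chi_0=1$ and $\chi_n=\chi$. By the Smith normal form, there are matrices $W_1,W_2$, invertible over $\mathbb F[x]$, with
$$
R(x):=(xI-A)^{-1}=W_1\operatorname{diag}(1/f_1,\ldots,1/f_n)\,W_2. \tag{2.1}
$$

An *operation* is an arithmetic operation or equality test on field elements, an operation on integers of $O(\log n)$ bits, or a uniform random draw from a finite set $S\subseteq\mathbb F$. Storage is measured in field elements and such integers. We never use products by $A^{\mathrm T}$.

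We call $\mathbb F$ *large* if it has at least $n^4$ elements, and then take $|S|\ge n^4$. "With high probability" means with probability $1-O(1/n)$, uniformly in $A$. We write $\mathsf M(n)$ for the cost of multiplying polynomials of degree $O(n)$ in linear storage. We may take $\mathsf M(n)=O(n\log n\log\log n)$; see Cantor and Kaltofen (1991). For rational functions, $O(x^{-j})$ refers to the expansion in powers of $1/x$.

### 2.2. Krylov moments and Hankel matrices

Given an $N\times N$ matrix $B$ and vectors $b,c$, define
$$
\alpha_j=c^{\mathrm T}B^jb,\qquad H_m=(\alpha_{i+j})_{0\le i,j<m}. \tag{2.2}
$$
The *generator* of the moments $\alpha_j$ is the monic polynomial $\sum_i\gamma_ix^i$ of least degree such that $\sum_i\gamma_i\alpha_{i+j}=0$ for all $j\geq0$. It divides every polynomial that annihilates $B$. If $\det H_m\ne0$, its degree is at least $m$.

The generator can be computed with $2N$ products by $B$, $O(N^2)$ operations and $O(N)$ storage. For random $b$ and $c$ it is usually the minimal polynomial of $B$; see Appendix A.1.

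## 3. Properties of matrices with delayed feedback

### 3.1. Explicit form of the characteristic polynomial

Let $1\le k\le n$ and $L\ge1$. Let $U$ and $V$ be $n\times k$ matrices, and let $D(x)=\sum_{i=1}^LD_ix^{L-i}$, where each $D_i$ is a diagonal $k\times k$ matrix. Define a matrix $B$ of order $N=n+kL$ by
$$
B(y,z_1,\ldots,z_L)=\Big(Ay+U\sum_{i=1}^LD_iz_i,\ V^{\mathrm T}y,\ z_1,\ldots,z_{L-1}\Big), \tag{3.1}
$$
for $y\in\mathbb F^n$ and $z_i\in\mathbb F^k$. Put $G(x)=V^{\mathrm T}R(x)U$ and
$$
g(x)=\chi_k(x)\det\{x^LI_k-D(x)G(x)\}. \tag{3.2}
$$

**Theorem 3.1.** *For all $U$, $V$ and $D$, the function $g$ is a monic polynomial of degree $kL+\deg\chi_k$, and*
$$
\det(xI-B)=x^{kL}\det\{xI-A-x^{-L}UD(x)V^{\mathrm T}\}=g\,\chi/\chi_k. \tag{3.3}
$$

Thus the feedback replaces the factor $\chi_k$ of $\chi$ by $g$. Although the roots move, $g$ retains exact information about $\chi_k$. Suppose that $D(x)=a(x)T$, where $a$ is a polynomial of degree less than $L$ and $T=\operatorname{diag}(t_1,\ldots,t_k)$.

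If $a=1$, then $G=O(x^{-1})$ gives $g=x^{kL}\chi_k\{1+O(x^{-L-1})\}$. Hence
$$
\frac{\chi_k'}{\chi_k}=\frac{g'}{g}-\frac{kL}{x}+O(x^{-L-2}). \tag{3.4}
$$
The coefficient of $x^{-j-1}$ on the left is the sum of the $j$th powers of the roots of $\chi_k$. So $g$ determines these moments for $0\le j\le L$.

For general $a$, formula (3.2) gives instead
$$
\chi_k(\xi)=\xi^{-kL}g(\xi)\qquad\text{whenever } a(\xi)=0\text{ and }\xi f_1(\xi)\ne0. \tag{3.5}
$$

### 3.2. Recovery from a single Krylov sequence

From now on $U$ and $V$ are Hankel matrices, $U_{ij}=u_{i+j-1}$ and $V_{ij}=v_{i+j-1}$. A product by $B$ then costs one call and $O(\mathsf M(n)+kL)$ operations, in storage $O(N)$.

**Theorem 3.2.** *Let $A$ be nonsingular, and let $D=aT$, where $\deg a<L$ and $a$ is coprime to $xf_1$. Draw the entries of $u,v,t,b,c$ independently and uniformly from $S$. With probability at least $1-3N^2/|S|$, the polynomial $g$ is coprime to $f_1$ and the generator of the moments (2.2) equals $f_{k+1}g$.*

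On this event, the greatest common divisor of the generator and $f_1$ is $f_{k+1}$, and division gives $g$. Once $f_1$ is known, one Krylov sequence therefore yields both polynomials.

## 4. Implementation

### 4.1. Algorithm for zero or large characteristic

We process the invariant factors in groups. Starting from $k_0=0$, define
$$
\phi_i=f_{k_i+1},\qquad d_i=\deg\phi_i,\qquad k_{i+1}=\min\{n,\lceil 2n/d_i\rceil\}, \tag{4.1}
$$
and stop at the first index $r$ with $d_r=0$. The $i$th group has product $h_i=\chi_{k_{i+1}}/\chi_{k_i}$. Every invariant factor in this group divides $\phi_i$, and
$$
\chi=h_0\cdots h_{r-1},\qquad k_{i+1}d_i\le3n. \tag{4.2}
$$
The algorithm discovers the sequence (4.1) as it proceeds.

1. Compute $f_1$. Replace $A$ by $A-\tau I$, for a random $\tau\in S$ with $f_1(\tau)\neq0$, and shift $f_1$ accordingly. Now $A$ is nonsingular. Put $\sigma_0=0$.

2. For $i=0,1,\ldots$, while $d_i>0$, carry out the following *round*.
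   - Apply Theorem 3.2 with $k=k_{i+1}$, $L=d_i$ and $a=1$, obtaining $\phi_{i+1}$ and $g$.
   - Let $\sigma_{i+1}$ be the sum of the terms in $x^{-1},\ldots,x^{-L}$ of $g'/g-kL/x$.
   - Let $p_i$ be the polynomial part of $\phi_i(\sigma_{i+1}-\sigma_i)$.

3. Use the identity, proved in Section 7.4,
$$
\sum_{i=0}^{r-1}\frac{p_i}{\phi_i}=\frac{\chi'}{\chi}=\sum_{j\ge0}\operatorname{tr}(A^j)\,x^{-j-1}, \tag{4.3}
$$
to find $\operatorname{tr}(A^j)$ for $j\le n$. Recover $\chi$ by Newton's identities, and undo the shift.

The sum in (4.3) is accumulated during the rounds, over the common denominator $f_1$. Only Newton's identities restrict the characteristic.

### 4.2. Modified algorithm for finite fields

In small characteristic, (4.3) gives the multiplicities only modulo the characteristic. Over a finite field we therefore use (3.5).

Enlarge $\mathbb F$, if necessary, so that it has at least $n^6$ elements. Run steps 1 and 2 to find the $k_i$ and $\phi_i$. Fix $i<r$, and compute the distinct monic irreducible factors $P_1,\ldots,P_s$ of $\phi_i$. Then $s\le d_i$ and $h_i=\prod_jP_j^{m_j}$, with unknown exponents $m_j\le n$.

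Let $\ell$ be a prime other than the characteristic. Take the smallest extension $\mathbb E$ of $\mathbb F$ that contains a primitive $\ell$th root of unity $\zeta$, and put $Q=|\mathbb E|$. For $y\in\mathbb E^*$, define $\operatorname{ind}y\in\mathbb F_\ell$ by
$$
y^{(Q-1)/\ell}=\zeta^{\operatorname{ind}y}.
$$
Draw $\xi_1,\ldots,\xi_s$ independently and uniformly from the elements of $\mathbb E$ that are not roots of $xf_1$. Repeat until the matrix
$$
C=\big(\operatorname{ind}P_j(\xi_l)\big)_{1\le l,j\le s}
$$
is nonsingular.

Now apply Theorem 3.2 over $\mathbb E$, with $a=\prod_l(x-\xi_l)$ and $L=s+1$. Do this for $k=k_{i+1}$ and, if $i>0$, for $k=k_i$. By (3.5) we obtain all the values $h_i(\xi_l)$. The system
$$
C\,(m_1,\ldots,m_s)^{\mathrm T}=\big(\operatorname{ind}h_i(\xi_l)\big)_{l\le s} \tag{4.4}
$$
then determines the $m_j$ modulo $\ell$. Repeat for the smallest admissible primes until their product exceeds $n$, and apply the Chinese remainder theorem. The matrix $C$ is never stored; see Section 7.5.

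## 5. Complexity of the algorithms

### 5.1. Introduction

Let $\mu$ be the number of distinct nonconstant invariant factors of $A$. It can be of order $n^{1/2}$. Villard (2000) computes the Frobenius form, and hence $\chi$, from $O(\mu\log n)$ minimal polynomials. In the worst case this takes $O(n^{3/2}\log n)$ calls and $n^{5/2}(\log n)^{O(1)}$ operations. Dumas, Pernet and Saunders (2009) reach $O(n^{3/2})$ calls over suitable finite fields, under a conjecture on the rank of a matrix of discrete logarithms. Eberly (2000) uses $O(n)$ calls but up to order $n^3$ operations.

One can also read off $A$ with $n$ calls and spend $O(n^\omega)$ operations, where $\omega$ is an exponent for matrix multiplication; see Neiger and Pernet (2021). Block Krylov methods bring several related sparse problems down to about $n^{3-1/(\omega-1)}$ operations; see Eberly et al. (2007) and Giesbrecht (2026). These approaches use superlinear storage, and their exponents equal 2 only if $\omega=2$. The results below make no use of fast matrix multiplication.

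### 5.2. Main results

The first result bounds the number of rounds.

**Theorem 5.1.** *The sequence (4.1) terminates, with $r\le\mu$. If $r\ge2$, then $(r-1)^{r-1}\le\deg f_1$. In particular, $r=O(\log n/\log\log n)$.*

Each round costs about as much as one minimal polynomial computation, which leads to our main theorem.

**Theorem 5.2.** *Over any large field, the algorithm of Section 4.1 with high probability computes $\chi'/\chi$ using at most $(8r+2)n$ calls, $O(rn\,\mathsf M(n))$ operations and $O(n)$ storage.*

*Over any field of characteristic zero or greater than $n$, the characteristic polynomial can be computed, with high probability, using*
$$
O\Big(\frac{n\log n}{\log\log n}\Big)\ \text{calls},\qquad O(n^2\log^2n)\ \text{operations},\qquad O(n)\ \text{storage}.
$$

The next theorem places no condition on the size or characteristic of a finite field.

**Theorem 5.3.** *Over $\mathbb F_q$, the algorithm of Section 4.2 with high probability computes $\chi$ using $n(\log n)^{O(1)}$ calls, $n^2(\log n)^{O(1)}\log q$ operations and $n(\log n)^{O(1)}$ storage.*

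### 5.3. Consequences and further results

**5.3.1. Sparse and structured matrices.** Suppose that a call costs $n(\log n)^{O(1)}$ operations, as it does when $A$ has that many nonzero entries. Then Theorems 5.2 and 5.3 give $\chi$ in $n^2(\log n)^{O(1)}$ operations in total, with an extra factor $\log q$ in the second case.

**5.3.2. Dimensions of eigenspaces.** Let $\nu(\lambda)=\dim\ker(\lambda I-A)$, for $\lambda$ in the algebraic closure of $\mathbb F$. Giving each channel its own polynomial lets us run a binary search for every $\nu(\lambda)$ at once.

**Theorem 5.4.** *Over any large field one can compute, with high probability, polynomials $w_1,\ldots,w_n$ such that the roots of $w_m$ are exactly the $\lambda$ with $\nu(\lambda)=m$. The cost is $O(rn\log n)$ calls, $O(rn\,\mathsf M(n)\log n)$ operations and $O(n)$ storage.*

If $A$ is diagonalizable over the algebraic closure, the $w_m$ that we construct are squarefree and $f_j=\prod_{m\ge j}w_m$. This gives the whole Frobenius form, in any characteristic.

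**5.3.3. What remains open.** At least $n$ calls are necessary in general. Indeed, for uniformly random $A$ over a finite field, the trace remains uniform given the answers to any $n-1$ calls. Theorem 5.2 attains Kaltofen's $O(n)$ whenever $r$ is bounded, and Theorem 5.1 gives $r\le10$ for all $n<10^{10}$. Whether $O(n)$ calls always suffice in linear storage remains open.

Our results do not give the Frobenius form of a general matrix. Nor do they give $\chi$ for nondiagonalizable matrices over infinite fields of positive characteristic at most $n$.

## 6. Illustrations

The first example can be checked by hand. Let $A=\operatorname{diag}(1,1,1,2,2)$ over $\mathbb Q$, so that $f_1=f_2=(x-1)(x-2)$ and $f_3=x-1$. Take $k=L=2$, $a=1$, $T=\operatorname{diag}(1,-1)$ and $u=v=(0,1,0,0,1,0)$. Then $G=(2x-3)f_1^{-1}I_2$, and
$$
g=x^4f_1^2-(2x-3)^2=x^8-6x^7+13x^6-12x^5+4x^4-4x^2+12x-9.
$$
The minimal polynomial of $B$ is $(x-1)g$, which exposes $f_3$. Neither 1 nor 2 is a root of $g$. Nevertheless $g'/g-4/x=4/x+6/x^2+\cdots$, and the polynomial part of $f_1$ times this series is $4x-6$. Since
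$$
\frac{4x-6}{f_1}=\frac2{x-1}+\frac2{x-2},
$$
we recover $\chi_2=(x-1)^2(x-2)^2$.

For the second example, let $A$ be diagonalizable, with $m\geq2$ eigenvalues of multiplicities $1,2,\ldots,m$. Here $n=m(m+1)/2$ and $\mu=m$. A method that finds the distinct invariant factors one at a time needs about $(2n)^{1/2}$ Krylov sequences. In (4.1), however, $d_0=m$ and $k_1=m+1$, so $r=1$. Two Krylov sequences, and at most $8n$ calls, give the characteristic polynomial.

## 7. Technical arguments

### 7.1. Proof of Theorem 3.1

The diagonal block of $xI-B$ belonging to $(z_1,\ldots,z_L)$ is triangular, with determinant $x^{kL}$. Its Schur complement is
$$
xI-A-U\sum_{i=1}^LD_ix^{-i}V^{\mathrm T}=xI-A-x^{-L}UD(x)V^{\mathrm T}. \tag{7.1}
$$
This gives the first equality in (3.3). The second follows from $\det(I-XY)=\det(I-YX)$.

Since $D$ is diagonal, expansion in principal minors gives
$$
g=\sum_{J\subseteq\{1,\ldots,k\}}(-1)^{|J|}\,x^{L(k-|J|)}\Big(\prod_{j\in J}D_{jj}(x)\Big)\,\chi_k\det G_{JJ}. \tag{7.2}
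$$
By (2.1) and the Cauchy–Binet formula, an $i\times i$ minor of $G$ is a polynomial combination of the functions $1/(f_{j_1}\cdots f_{j_i})$ with $j_1<\cdots<j_i$. For $i\le k$, each of these denominators divides $\chi_k$. Thus every term of (7.2) is a polynomial in $x$ and in the entries of $U$, $V$ and the $D_i$.

Finally, $DG=O(x^{L-2})$, so $g$ has the same leading term as $x^{kL}\chi_k$. ∎

### 7.2. Proof of Theorem 3.2

In Steps 1–3 the entries of $u,v,t$ are indeterminates. Let $\Omega$ be an algebraic closure of $\mathbb F(u,v)$, and let $\overline{\mathbb F}\subseteq\Omega$ be the algebraic closure of $\mathbb F$. Eigenvalues of $B$ are taken in an algebraic closure of $\Omega(t)$.

*Step 1: $g$ has no root in $\Omega$.* Let $U_I$ be the $k\times k$ minor of $U$ on the rows $I=\{i_1<\cdots<i_k\}$. Order monomials lexicographically, with $u_1>u_2>\cdots$. The variable of least index in this submatrix is $u_{i_1}$, and it occurs only in the top left corner. By induction, the leading monomial of $U_I$ is
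$$
u_{i_1}u_{i_2+1}\cdots u_{i_k+k-1}.
$$
This monomial determines $I$. The same holds for $V$, so the products $V_IU_J$ are linearly independent over $\overline{\mathbb F}$.

Let $R_{I,J}$ denote the $k\times k$ minors of $R$. By Cauchy–Binet,
$$
\Delta_k(x):=\chi_k\det G=\sum_{I,J}V_IU_J\,\chi_kR_{I,J}.
$$
By (2.1), each $\chi_kR_{I,J}$ is a polynomial, and $1/\chi_k$ is a polynomial combination of the $R_{I,J}$. The polynomials $\chi_kR_{I,J}$ therefore have no common root. It follows that
$$
\Delta_k(\lambda)\ne0\quad\text{in }\overline{\mathbb F}[u,v],\qquad\text{for every }\lambda\in\overline{\mathbb F}. \tag{7.3}
$$

Now let $\xi\in\Omega$, and regard $g(\xi)$ as a polynomial in $t$. If $\xi f_1(\xi)\ne0$, its constant term $\xi^{kL}\chi_k(\xi)$ is nonzero. Otherwise $\xi\in\overline{\mathbb F}$ and $a(\xi)\ne0$. In that case (7.2) shows that the coefficient of $t_1\cdots t_k$ is $\{-a(\xi)\}^k\Delta_k(\xi)$, which is nonzero by (7.3).

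So $g(\xi)\ne0$ in both cases. In particular, $g$ is coprime to $xf_1$.

*Step 2: each root $\xi$ of $g$ has a single Jordan block in $B$.* By Step 1, $\xi$ is nonzero and is not an eigenvalue of $A$. By (7.1), and because $I-XY$ and $I-YX$ have kernels of equal dimension,
$$
\dim\ker(\xi I-B)=\dim\ker\{\xi^LI_k-a(\xi)TG(\xi)\}.
$$
Suppose that this dimension is at least 2. Then every principal minor of order $k-1$ of $x^LI_k-aTG$ vanishes at $\xi$.

Let $\Omega_j=\Omega(t_i:i\ne j)$. The minor that omits index $j$, multiplied by $\chi_k$, is a monic polynomial over $\Omega_j$. The minimal polynomial $\pi$ of $\xi$ over $\Omega(t)$ divides it, so the coefficients of $\pi$ are algebraic over $\Omega_j$. They lie in the purely transcendental extension $\Omega_j(t_j)$, and therefore in $\Omega_j$.

This holds for every $j$, so $\pi$ has coefficients in $\bigcap_j\Omega_j=\Omega$. Hence $\xi\in\Omega$, contrary to Step 1.

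*Step 3: the Jordan blocks at a root $\lambda$ of $f_1$.* Let $e_j$ be the order of $f_j$ at $\lambda$. For $i\ge0$, let $n_i(A)$ and $n_i(B)$ count the Jordan blocks at $\lambda$ of size greater than $i$.

Let $\Lambda$ be the localization of $\Omega(t)[x]$ at $x-\lambda$, and let $\mathcal M_A$ and $\mathcal M_B$ be the cokernels of $xI-A$ and $xI-B$ over $\Lambda$. Then $n_i(A)$ is the least number of generators of $(x-\lambda)^i\mathcal M_A$, and similarly for $B$.

Since $\lambda\ne0$, the element $x$ is a unit in $\Lambda$, and so $\mathcal M_B$ is isomorphic to the cokernel of (7.1). Both modules therefore map onto
$$
\mathcal Q=\Lambda^n\big/\{(xI-A)\Lambda^n+U\Lambda^k\}.
$$
The kernel of $\mathcal M_A\to\mathcal Q$ is generated by $k$ elements. So is each of its submodules, because $\Lambda$ is a principal ideal domain. This applies in particular to the kernel of the surjection $(x-\lambda)^i\mathcal M_A\to(x-\lambda)^i\mathcal Q$, whose target is generated by $n_i(B)$ elements. Hence
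$$
n_i(B)\ge\max\{n_i(A)-k,0\}. \tag{7.4}
$$

Sum (7.4) over $i\ge0$. The right side gives $\sum_{j>k}e_j$. The left side gives the order of $\det(xI-B)$ at $\lambda$, which is also $\sum_{j>k}e_j$, by (3.3) and Step 1. Thus equality holds in (7.4) for every $i$. The largest block of $B$ at $\lambda$ therefore has size $e_{k+1}$, where size zero means that there is none.

By (3.3), Steps 2 and 3 cover all eigenvalues of $B$. So the minimal polynomial of $B$ is $f_{k+1}g$.

*Step 4: specialization.* The identity $(f_{k+1}g)(B)=0$ is polynomial in $u,v,t$, and so it holds for all values of these variables.

Put $m=\deg(f_{k+1}g)\le N$. By Appendix A.1, applied over $\mathbb F(u,v,t)$, the determinant of $H_m$ is a nonzero polynomial in $u,v,t,b,c$. The entries of $B$ have degree at most 2, so $\alpha_j$ has degree at most $2j+2$. Hence $\det H_m$ has degree at most $2m^2\le2N^2$.

By (7.2), the coefficients of $g$ have degree at most $3k$. The resultant of $f_1$ and $g$ is therefore a polynomial of degree at most $3kn\le N^2$, and it is nonzero by Step 1.

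By the Schwartz–Zippel lemma, both polynomials are nonzero at the random point with probability at least $1-3N^2/|S|$. On that event $g$ is coprime to $f_1$. Moreover, the generator divides $f_{k+1}g$ and has degree at least $m$, so the two are equal. ∎

### 7.3. Proof of Theorem 5.1

The degrees of the $f_j$ are nonincreasing and sum to $n$, so $(k_i+1)d_i\le n$.

Suppose that $i\ge1$ and $d_i>0$. Then $k_i<n$, so $k_i\ge2n/d_{i-1}$ by (4.1), and consequently $d_i<d_{i-1}/2$. Thus the sequence terminates. Also $\phi_0,\ldots,\phi_{r-1}$ are distinct, which gives $r\le\mu$.

For $1\le i\le r-1$ we have $k_i-k_{i-1}\ge n/d_{i-1}$. Each $f_j$ with $k_{i-1}<j\le k_i$ has degree at least $d_i$. Therefore
$$
n\ge\sum_{i=1}^{r-1}(k_i-k_{i-1})d_i\ge n\sum_{i=1}^{r-1}\frac{d_i}{d_{i-1}}.
$$
The inequality of arithmetic and geometric means now yields
$$
\frac1{d_0}\le\frac{d_{r-1}}{d_0}=\prod_{i=1}^{r-1}\frac{d_i}{d_{i-1}}\le(r-1)^{-(r-1)}.
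$$
Since $d_0=\deg f_1$, the theorem follows. ∎

### 7.4. Proof of Theorem 5.2

By (4.2), each round uses a matrix of order $N\le4n$. By Theorem 3.2 and Appendix A.1, the probability that step 1 or any round fails is $O(rn^2/|S|)=O(1/n)$. Assume that none fails.

By (3.4), $\sigma_{i+1}=\chi_{k_{i+1}}'/\chi_{k_{i+1}}+O(x^{-d_i-1})$. We also have $\sigma_i=\chi_{k_i}'/\chi_{k_i}+O(x^{-d_i-1})$, trivially when $i=0$ and because $d_{i-1}\ge d_i$ otherwise. Hence
$$
\phi_i(\sigma_{i+1}-\sigma_i)=\phi_i\frac{h_i'}{h_i}+O(x^{-1}).
$$
The first term on the right equals
$$
\sum_{k_i<j\le k_{i+1}}(\phi_i/f_j)\,f_j',
$$
which is a polynomial. Therefore $p_i=\phi_ih_i'/h_i$, and summing $p_i/\phi_i$ over $i$ proves (4.3).

Step 1 uses at most $2n$ calls. Each round uses at most $8n$ calls and $O(n\,\mathsf M(n))$ operations to form the moments. Computing generators, greatest common divisors, quotients, series expansions and shifts takes $O(n^2)$ operations and $O(n)$ storage by classical methods. Between rounds we keep only $f_1$, the current $k_i$, $\phi_i$ and $\sigma_i$, and the numerator of the partial sum in (4.3). This proves the first assertion.

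In characteristic zero or greater than $n$, Newton's identities give $\chi$ in a further $O(n^2)$ operations and $O(n)$ storage. If such a field is not large, it is finite with more than $n$ elements, and its extension of degree 4 is large. Working there multiplies all costs by a constant. The second assertion now follows from Theorem 5.1 and the bound on $\mathsf M(n)$. ∎

### 7.5. Proof of Theorem 5.3

We may assume that $n$ exceeds a fixed constant, since otherwise $A$ can be read off and treated directly. By Chebyshev's estimate, the primes $\ell$ that we need are $O(\log n)$. Every field $\mathbb E$ therefore has degree $O(\log^2n)$ over $\mathbb F_q$. A call over $\mathbb E$ costs that many calls over $\mathbb F_q$, and invariant factors are unchanged by field extension. Fix $i$ and $\ell$.

*Nonsingularity of $C$.* Let $\rho=(\operatorname{ind}P_j(\xi))_{j\le s}$ be a random row of $C$, and let $w\in\{0,\ldots,\ell-1\}^s$ be nonzero. The $P_j$ are separable and pairwise coprime, so $P^w=\prod_jP_j^{w_j}$ is not an $\ell$th power.

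The map $y\mapsto\exp(2\pi\mathrm i\operatorname{ind}y/\ell)$ is a multiplicative character of order $\ell$. Apply Weil's bound from Appendix A.2, and allow for the at most $n+1$ excluded points. Since $Q\ge n^6$, we obtain
$$
\big|E\exp(2\pi\mathrm i\,\rho\cdot w/\ell)\big|\le\eta:=\frac{nQ^{1/2}+n+1}{Q-n-1}=O(n^{-2}).
$$
Averaging over the annihilator of a subspace of codimension $j$ shows that $\rho$ lies in that subspace with probability at most $\ell^{-j}+\eta$. The rows are independent, so
$$
P(\det C\ne0)\ge\prod_{j=1}^s(1-\ell^{-j}-\eta)\ge\prod_{j\ge1}(1-2^{-j})-n\eta\ge\frac14 .
$$
Thus $O(\log n)$ attempts suffice, except with probability $O(n^{-2})$.

*Solving (4.4).* The $l$th entry of $Cw$ is $\operatorname{ind}P^w(\xi_l)$, and $\deg P^w\le\ell n$. We form $P^w$ by a product tree, evaluate it at all the $\xi_l$, and find the indices by repeated squaring. A product by $C$ therefore takes $n(\log n)^{O(1)}\log q$ operations and $n(\log n)^{O(1)}$ storage.

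Apply Appendix A.1 to $C$, over an extension of $\mathbb F_\ell$ of degree $O(\log n)$ with at least $n^4$ elements. Except with probability $O(n^{-3})$, this gives the minimal polynomial of $C$ from $O(n\log n)$ products over $\mathbb F_\ell$. Its constant term decides whether $C$ is nonsingular. If it is, the minimal polynomial expresses $C^{-1}$ as a polynomial in $C$, and at most $s$ more products solve (4.4).

*The remaining costs.* We have $\deg a=s<L$, and $a$ is coprime to $xf_1$, so Theorem 3.2 applies. Since $L\le2d_i$, (4.2) gives $N\le7n$. Each of the two Krylov sequences thus takes $O(n)$ calls and $O(n\,\mathsf M(n))$ operations over $\mathbb E$, and fails with probability $O(n^{-2})$.

Factoring $\phi_i$ and constructing the fields fit within the stated bounds, by Appendix A.2. To find $\zeta$, raise random nonzero elements to the power $(Q-1)/\ell$ until the result differs from 1. There are $O(\log^2n)$ pairs $(i,\ell)$, and adding their costs and failure probabilities completes the proof. ∎

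### 7.6. Proof of Theorem 5.4

Run steps 1 and 2 of Section 4.1, so that $A$ is nonsingular and the $k_i$ and $\phi_i$ are known. Fix $i<r$, and put $k=k_{i+1}$ and $L=d_i+1$. Then $kL\le6n$.

Let $\psi$ be the largest monic divisor of $\phi_i$ that is coprime to $\phi_{i+1}$. Its roots are exactly the $\lambda$ with $k_i<\nu(\lambda)\le k$. We maintain a factorization of $\psi$ into pairwise coprime polynomials $w$. Each carries an interval of integers that contains $\nu(\lambda)$ for all its roots. Initially there is one factor, with the interval $(k_i,k]$.

Let $\theta_w$ be the midpoint of the interval of $w$, rounded down. Form $B$ as in (3.1), with
$$
D=\operatorname{diag}(t_1a_1,\ldots,t_ka_k),\qquad a_j=\prod_{w:\ \theta_w<j}w .
$$
If $\lambda$ is a root of $w$, then $a_j(\lambda)\ne0$ exactly when $j\le\theta_w$. Write $\nu=\nu(\lambda)$.

If $\nu>\theta_w$, then $UD(\lambda)V^{\mathrm T}$ has rank less than the nullity of $\lambda I-A$. By (3.3), $\lambda$ is an eigenvalue of $B$ for all $u,v,t$.

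If $\nu\le\theta_w$, then by (3.3) and (7.2) the coefficient of the monomial $t_1\cdots t_\nu$ in $\det(\lambda I-B)$ is
$$
(-1)^\nu\lambda^{L(k-\nu)}\,a_1(\lambda)\cdots a_\nu(\lambda)\,(\chi/\chi_\nu)(\lambda)\,\Delta_\nu(\lambda),
$$
where $\Delta_\nu$ is formed from the first $\nu$ columns of $U$ and $V$. This coefficient is nonzero, by (7.3) and because $f_{\nu+1}(\lambda)\ne0$. So $\det(\lambda I-B)$ is a nonzero polynomial in $u,v,t$, of degree at most $3k$.

Choose $u,v,t,b,c$ at random and compute the generator $\gamma$. Except with probability $O(n^2/|S|)$, every root $\lambda$ of every $w$ satisfies
$$
\gamma(\lambda)=0\quad\Longleftrightarrow\quad\nu(\lambda)>\theta_w .
$$
Split each $w$ into $\gcd(w,\gamma^{\deg w}\bmod w)$ and its cofactor, discard constant factors, and halve the intervals accordingly.

The $a_j$ are nested products, so they can be formed in $O(n^2)$ operations. The splitting takes $O(n\,\mathsf M(n))$ operations in total. One halving therefore costs $O(n)$ calls, $O(n\,\mathsf M(n))$ operations and $O(n)$ storage.

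After $O(\log n)$ halvings every interval is a single integer. Let $w_m$ be the product of the factors labelled $m$. Doing this for each $i<r$, and undoing the shift, proves the theorem. ∎

## Appendix

### A.1. Wiedemann's algorithm

The Schwartz–Zippel lemma states that a nonzero polynomial of total degree $\delta$ vanishes at a uniformly random point with coordinates in $S$ with probability at most $\delta/|S|$; see Schwartz (1980) and Zippel (1979).

Let $B$ be an $N\times N$ matrix over any field, with minimal polynomial of degree $m$. There is a vector $b$ for which $b,Bb,\ldots,B^{m-1}b$ are linearly independent. Choose $c$ so that $\alpha_0=\cdots=\alpha_{m-2}=0$ and $\alpha_{m-1}=1$. Then $\det H_m=\pm1$.

So $\det H_m$ is a nonzero polynomial of degree $2m$ in $b$ and $c$. For random $b$ and $c$, the generator therefore equals the minimal polynomial with probability at least $1-2N/|S|$, as in Kaltofen and Pan (1991). The Berlekamp–Massey algorithm finds the generator from $\alpha_0,\ldots,\alpha_{2N-1}$ in $O(N^2)$ operations and $O(N)$ storage; see Massey (1969).

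### A.2. Facts about finite fields

Weil's bound is used in the form of Theorem 5.41 of Lidl and Niederreiter (1997). Let $\kappa$ be a multiplicative character of order $\ell>1$ of $\mathbb F_Q$, with $\kappa(0)=0$. Let $P$ be a monic polynomial that is not an $\ell$th power and has $d\geq1$ distinct roots in its splitting field. Then
$$
\Big|\sum_{\xi\in\mathbb F_Q}\kappa\{P(\xi)\}\Big|\le(d-1)Q^{1/2}.
$$

We also use the following algorithms from Chapters 10 and 14 of von zur Gathen and Gerhard (2013).

- A product of polynomials of total degree $n$, and evaluation of a polynomial of degree $n$ at $n$ points, each take $n(\log n)^{O(1)}$ operations.
- Factoring in degree $n$ over $\mathbb F_Q$ takes an expected $n^2(\log n)^{O(1)}\log Q$ operations and $n(\log n)^{O(1)}$ storage.
- An irreducible polynomial of degree $e$ over $\mathbb F_Q$ can be found in an expected $e^{O(1)}\log Q$ operations.

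With $O(\log n)$ restarts, the expected bounds hold with probability $1-O(n^{-2})$, at the price of a logarithmic factor.
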